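\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\FF}{\mathcal F}
\newcommand{\nn}{\mathfrak n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\dist}{dist}

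\begin{document}

\title[Prescribing the Laplacian up to unitary equivalence]{Manifolds with many wormholes: prescribing the Laplacian up to unitary equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which self-adjoint operators with a half-line in their spectrum are unitarily equivalent to the Laplacian of a complete connected Riemannian manifold. There are exactly three conditions: the operator is non-negative, the bottom of its spectrum is not a multiple eigenvalue, and an eigenvalue with only finitely many states below it has finite multiplicity. They suffice in every dimension $m\ge2$, and for $m\ge3$ on every connected non-compact manifold. Gaps, eigenvalues, spectral types and multiplicities can therefore be prescribed simultaneously and exactly. On a bounded energy interval the characterisation needs no further hypothesis. The manifold is built shell by shell, and the error made in each shell is removed by a trace class correction further out.
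\end{abstract}

\maketitle

\section{Introduction}

Thin handles are a standard tool for building manifolds with given spectral features. Ann\'e and Post~\cite{AP25} proved norm resolvent convergence for possibly non-compact manifolds carrying many small handles, or \emph{wormholes}, and deduced the existence of spectral gaps and of eigenvalues inside them. A convergence theorem of this kind locates the spectrum only up to an error, and it does not control the type or the multiplicity of the essential spectrum. This article deals with the exact question behind such constructions: \emph{which self-adjoint operators are Laplacians?}

\subsection{Main results and examples}

The Laplacian $H$ of a complete connected Riemannian manifold has the following properties.
\begin{itemize}
\item[(H1)] $H\ge0$.
\item[(H2)] $\dim\ker(H-\inf\sigma(H))\le1$.
\item[(H3)] If $\one_{(-\infty,\lambda)}(H)$ has finite rank, then $\dim\ker(H-\lambda)<\infty$.
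\end{itemize}
The first two are classical, and the third follows from~\cite{Dev}. We show that there are no other restrictions, in two senses.
\begin{itemize}
\item \textbf{The whole operator.} If $\sigma(H)$ contains a half-line, then (H1)--(H3) imply that $H$ is unitarily equivalent to the Laplacian of a complete manifold of any given dimension $m\ge2$. For $m\ge3$ the underlying non-compact manifold can be prescribed too (Theorem~\ref{thm:main}).
\item \textbf{Bounded energy intervals.} The operators that occur as the part of such a Laplacian in $[0,E]$ are exactly those with spectrum in $[0,E]$ that satisfy (H2) and (H3) (Corollary~\ref{cor:window}).
\end{itemize}
For instance, $\R^3$ carries complete metrics with simple spectrum and any given measure class supported on all of $[0,\infty)$. It also carries a complete metric of finite volume whose Laplacian is unitarily equivalent to the shifted Hamiltonian of the hydrogen atom.

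At each stage of the construction we have a compact manifold, the \emph{core}, coupled along its boundary to an abstract operator, the \emph{load}. Together they reproduce a part of $H$ exactly. We then turn a piece of the load into a new shell of the manifold. Three difficulties arise.

First, geometry realises a given operator only approximately, while spectral types are unstable. We remove each error exactly by changing the load. Second, the maximum principle restricts the signs of the couplings that geometry can produce. We keep one state of low energy in the load, which allows us to rotate all couplings to the right sign. It is the supply of such states that requires (H3). Third, completeness needs shells of definite thickness, although the permitted errors become uncontrollably small. We obtain the thickness by sending all couplings through a tunnelling barrier of length one.

\subsection{Previous works}

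The spectral effect of handles was studied by Chavel and Feldman~\cite{CF} and by Ann\'e~\cite{An}. For many handles see~\cite{BK,AP25}, and for the related case of many obstacles see~\cite{RT,AP21}.

The closest result to ours is Colin de Verdi\`ere's theorem~\cite{CdV}: any \emph{finite} initial part of the spectrum of a closed manifold of dimension at least three can be prescribed, with multiplicities. Corollary~\ref{cor:window} is its counterpart for non-compact manifolds, where a bounded interval may carry infinitely many eigenvalues and continuous spectrum. In one dimension, the spectral measures of Schr\"odinger operators are described by the theory of Gel'fand and Levitan~\cite{GL}.

For complete manifolds, any finite number of gaps was obtained in~\cite{Po,ST} and infinitely many in~\cite{Lo}. Khrabustovskyi~\cite{Kh} placed finitely many gaps up to a small error. Singular continuous spectrum appears in~\cite{Si}. Jitomirskaya and Liu embedded a given countable set of eigenvalues~\cite{JL1}, and singular continuous spectrum~\cite{JL2}, into absolutely continuous spectrum, with curvature bounds that we do not have here. Prescribed essential spectra are known for Neumann Laplacians on irregular domains~\cite{HSS}, and together with prescribed discrete spectra for one-dimensional operators with point interactions~\cite{BeK}. None of these works prescribes a Laplacian up to unitary equivalence.

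Several of our tools are borrowed. Approximating a graph and then correcting the error goes back to~\cite{CdV}, as does shrinking the metric outside a subdomain. The wormholes we use are the adhering handles of~\cite{AP25}, with a different pairing of their ends. Their substitute in fixed topology is a volume-preserving anisotropic metric, as in constructions of large first eigenvalues (see~\cite{CD} and its references). Two arguments in Section~\ref{sec:proofs} follow the proof of the Weyl--von Neumann theorem.

\subsection{Structure of the article}

Section~\ref{sec:setting} introduces cores and loads and deals with the sign problem. The results are stated in Section~\ref{sec:results}. Section~\ref{sec:barrier} treats the barrier, and Section~\ref{sec:geometry} passes from networks to manifolds. The main theorem is proved in Section~\ref{sec:proofs}. Appendix~\ref{app} contains the abstract correction and convergence results.

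\section{Setting of the problem}\label{sec:setting}

\subsection{Operators and their low parts}

Hilbert spaces are separable. By the spectral theorem we may take them real. The trace norm is denoted by $\|\cdot\|_1$, and $\one$ also stands for the vector $(1,\dots,1)$.

Let $A$ be self-adjoint and bounded below, and let $E\notin\sigma(A)$ be a real number, called the \emph{cut}. We write $P=P(A)=\one_{(-\infty,E)}(A)$ and call $A_<=A|_{\ran P}$ the \emph{low part} of $A$. An orthogonal projection $\Pi$ \emph{sees} $A$, with constant $\kappa>0$, if
\[
\|\Pi\xi\|\ge\kappa\|\xi\|\qquad(\xi\in\ran P).
\]
To compare operators in different spaces, we regard the spaces as closed subspaces of one Hilbert space and extend bounded operators by zero. Put
\[
d_E(A,A')=\|P(A)-P(A')\|_1+\|AP(A)-A'P(A')\|_1 .
\]
We say that $A_j\to A$ \emph{below $E$} if the $A_j$ are uniformly bounded below, their spectra eventually avoid a fixed neighbourhood of $E$, and $d_E(A_j,A)\to0$. If $\Pi$ sees $A$, then a small trace class perturbation acting in $\ran\Pi$ makes the low part of $A_j$ unitarily equivalent to $A_<$ (Corollary~\ref{cor:correct}).

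\subsection{Cores and loads}

\begin{definition}[core, load and system]
A \emph{core} is a compact connected Riemannian $m$-manifold $K$ with boundary, together with finitely many disjoint \emph{ports} $\Sigma_i\subset\partial K$ and real constants $c_i$, $i\in I$. Each port is a boundary sphere or an embedded $(m-1)$-cube. We allow $K=I=\emptyset$. The form of the core is
\[
\nn(u)=\int_K|du|^2+\sum_ic_i(\gamma_iu)^2 ,
\]
defined for those $u\in H^1(K)$ that have a constant trace $\gamma_iu$ on each port.

A \emph{load} consists of a Hilbert space $\KK$, a bounded self-adjoint operator $D$ in $\KK$, and vectors $b_i\in\KK$. The port $i$ is \emph{loaded} if $b_i\ne0$. A core and a load form a \emph{system}, whose operator $A$ in $L^2(K)\oplus\KK$ has the form
\begin{equation}\label{eq:system}
\nn(u)-2\sum_i\gamma_iu\,\ip{b_i}v+\ip{Dv}v .
\end{equation}
\end{definition}

We use \eqref{eq:system} to attach a load to any closed form $\nn$ with form-bounded functionals $\gamma_i$. For a system, $\sigma_\ess(A)=\sigma_\ess(D)$. If $\inf\sigma(D)>0$, the \emph{response matrix} is
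\[
\Lambda_{ik}=c_i\delta_{ik}-\ip{D^{-1}b_i}{b_k}.
\]
Thus $\ip{\Lambda y}y$ is the minimum, for given $\gamma u=y$, of all terms in \eqref{eq:system} other than $\int_K|du|^2$. The same description defines $\Lambda$ when a more complicated object is attached to $K$.

\subsection{Cooperative loads}

\begin{definition}[cooperative load]
A load is \emph{cooperative}, with \emph{pivot} $\psi$, \emph{pivot value} $\alpha$ and \emph{gap} $\vartheta>0$, if it can be written as
\[
\KK=\R\psi\oplus L^2(\Omega),\qquad D=\begin{pmatrix}\alpha&\ip q\cdot\\ q&\lambda+k\end{pmatrix},\qquad b_i=\beta_i\psi+a_i .
\]
Here $\|\psi\|=1$, $\Omega$ is a $\sigma$-finite measure space, $\lambda$ is a bounded function, and $k$ is a trace class integral operator. We require a \emph{majorant} $0\le p\in L^2(\Omega)$ such that
\begin{gather}
\operatorname{ess\,inf}\lambda>\alpha+\vartheta,\quad |q|\le\vartheta p,\quad |k(x,y)|\le\vartheta p(x)p(y),\quad \int(\lambda-\alpha)p^2<\frac\vartheta{200},\label{eq:C1}\\
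a_i\ge-\beta_ip\quad\text{and}\quad\int|a_i|\,p<\frac{\beta_i}{200}\qquad\text{for every loaded port $i$.}\label{eq:C2}
\end{gather}
\end{definition}

The singular value decomposition shows that the kernel of a trace class operator $T$ between $L^2$-spaces satisfies
\begin{equation}\label{eq:kernel}
|T(x,y)|\le t'(x)\,t(y),\qquad \|t\|^2=\|t'\|^2=\|T\|_1,
\end{equation}
with $t=t'$ if $T$ is self-adjoint.

A \emph{cell space} is a space $L=\operatorname{span}\{\psi,f_1,\dots,f_N\}$, where the $f_j$ are the normalised indicator functions of disjoint sets of finite positive measure, the \emph{cells}. There are cell spaces whose orthogonal projections $P_L$ tend strongly to the identity.

\begin{lemma}[stability]\label{lem:stable}
A cooperative load remains cooperative, with the same pivot and gap, under the following operations.
\begin{enumerate}
\item Small changes of $\lambda$ in $L^\infty$, of $D$ in trace norm, and of the non-zero $b_i$ in norm. One may also add a small non-negative function to $p$. The permitted size depends only on $\vartheta$, $|I|$, the margins in the strict inequalities, and bounds for $|\alpha|$, $\|\lambda\|_\infty$, $\|b_i\|$ and $1/\beta_i$.
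\item Compression to a cell space $L$ that approximates $p$ and the $a_i$ well enough. The margins are then at least half the original ones.
\item Enlarging $\Omega$ by a set on which $\operatorname{ess\,inf}\lambda>\alpha+\vartheta$, $a_i\ge0$ for the loaded ports, and $q$, $k$ vanish.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), multiply $p$ by a number close to one. Then add multiples of the function $t$ from \eqref{eq:kernel} and of the absolute values of the changes in the $a_i$. For (2), use the majorant $P_Lp$: the pointwise inequalities survive averaging over cells, and the integrals depend continuously on $p$ and $a_i$. For (3), extend $p$ by zero.
\end{proof}

\begin{lemma}[a basis with the right signs]\label{lem:basis}
Consider a cooperative load with $\Omega=\{1,\dots,N\}$, standard basis $f_j$, and $p>0$. Put $v=10p$, $s=(1-|v|^2)^{1/2}$ and
\begin{equation}\label{eq:basis}
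e_0=s\psi-v,\qquad e_j=f_j+v_j\Bigl(\psi-\frac v{1+s}\Bigr).
\end{equation}
Then $(e_x)_{0\le x\le N}$ is an orthonormal basis, $\psi_x:=\ip{e_x}\psi>0$, and
\begin{equation}\label{eq:signs}
\sum_jp_j|\ip{e_x}{f_j}|\le\frac{\psi_x}5,\qquad \ip{De_x}{e_y}<0\quad(x\ne y),\qquad \ip{b_i}{e_x}>0\quad(b_i\ne0).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:C1}, $|v|^2\le1/2$ and $\rho:=\ip{(\lambda-\alpha)v}v/(1+s)\le\vartheta/2$. Orthonormality is a direct computation. We have $\psi_0=s$ and $\psi_j=v_j$. The sum in \eqref{eq:signs} equals $|v|^2/10$ for $x=0$ and is at most $v_x(1+|v|^2)/10$ otherwise.

The off-diagonal entries of $\alpha\oplus\lambda$ in the new basis are
\[
-v_j(\lambda_j-\alpha-\rho)\qquad\text{and}\qquad-\frac{v_iv_j}{1+s}(\lambda_i+\lambda_j-2\alpha-\rho).
\]
Each is at most $-\frac\vartheta2\psi_x\psi_y$. The terms $q$ and $k$ contribute at most $\vartheta(\frac15+\frac15+\frac1{25})\psi_x\psi_y$. Finally, \eqref{eq:C2} gives $\ip{b_i}{e_0}\ge\beta_i(s-\frac1{20})$ and $\ip{b_i}{e_j}\ge\beta_iv_j(1-\frac1{10}-\frac1{20})$.
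\end{proof}

\begin{corollary}\label{cor:green}
If a load is cooperative and $\inf\sigma(D)>0$, then $\ip{D^{-1}b_i}{b_k}\ge0$ for all $i,k$.
\end{corollary}

\begin{proof}
A positive definite matrix with non-positive off-diagonal entries has an entrywise non-negative inverse. So the claim holds for the compressions to large cell spaces, and we pass to the limit.
\end{proof}

\begin{definition}[admissible system]
A system is \emph{admissible} with cut $E$ if the following hold.
\begin{itemize}
\item[(A1)] $\inf\sigma(A)>0$, $E\notin\sigma(A)$, and $\sigma_\ess(A)\cap(E,\infty)$ is finite.
\item[(A2)] The projection onto $\KK$ sees $A$.
\item[(A3)] The load is cooperative, and some port is loaded unless $K=\emptyset$.
\item[(A4)] All entries of $\Lambda\one$ are positive.
\end{itemize}
\end{definition}

\section{Main results}\label{sec:results}

\subsection{The characterisation}

Manifolds in this section are smooth, connected and without boundary, and metrics are smooth.

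\begin{theorem}[operators that are Laplacians]\label{thm:main}
Let $m\ge2$, and let $H$ be a self-adjoint operator in a separable Hilbert space whose spectrum contains a half-line. Then $H$ is unitarily equivalent to the Laplacian of a complete Riemannian $m$-manifold if and only if it satisfies \textup{(H1)--(H3)}. In that case:
\begin{enumerate}
\item[(a)] the manifold can be obtained from countably many spheres by attaching handles;
\item[(b)] if $m\ge3$, every non-compact $m$-manifold $X$ carries a complete metric whose Laplacian is unitarily equivalent to $H$.
\end{enumerate}
\end{theorem}

Statements (a) and (b) apply to the following corollaries as well.

\begin{corollary}[bounded energy intervals]\label{cor:window}
A self-adjoint operator with spectrum in $[0,E]$ is unitarily equivalent to the restriction of $\Delta$ to $\ran\one_{[0,E]}(\Delta)$, for some complete $m$-manifold, if and only if it satisfies \textup{(H2)} and \textup{(H3)}.
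\end{corollary}

\begin{proof}
Both conditions pass from $\Delta$ to the restriction. Conversely, apply the theorem to the direct sum of the given operator and multiplication by the variable in $L^2(E+1,\infty)$.
\end{proof}

\begin{corollary}[spectra and spectral measures]
Let $S\subset[0,\infty)$ be closed and contain a half-line. Then $S$ is the essential spectrum of a complete $m$-manifold. Moreover, for every probability measure $\nu$ with support $S$, some complete $m$-manifold has simple spectrum equal to $S$, with spectral measure equivalent to $\nu$.
\end{corollary}

\begin{proof}
A non-negative operator of multiplicity one satisfies (H1)--(H3). For the first claim, take simple positive eigenvalues whose set of accumulation points is $S$.
\end{proof}

\subsection{Examples and further remarks}

\begin{example}[the hydrogen atom]
The operator $\Delta_{\R^3}-2/|x|+1$, where $\Delta_{\R^3}\ge0$, has eigenvalues $1-n^{-2}$ of multiplicity $n^2$ and essential spectrum $[1,\infty)$. It is therefore unitarily equivalent to the Laplacian of a complete surface, and to that of a complete metric on $\R^3$. Both have finite volume, since $0$ is an eigenvalue.
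\end{example}

\begin{remark}[meaning of the conditions]
Condition (H3) can fail only at $\lambda=\inf\sigma_\ess(H)$. It excludes, for example, an operator whose spectrum begins with a simple eigenvalue followed by one of infinite multiplicity. Above $\inf\sigma_\ess(H)$ all multiplicities are allowed.
\end{remark}

\begin{remark}[what is not covered]
Theorem~\ref{thm:main} needs some hypothesis at high energy. Indeed, let $\rho$ be a distance function that is smooth near the support of a cut-off function $\chi$. The functions $\chi\cos(k\rho)$ show that $\dist(k^2,\sigma(\Delta))=O(k)$ on every manifold. A half-line is more than this bound requires, and we do not determine the optimal condition. In particular, purely discrete spectra are not treated. Our metrics come with no curvature bounds.
\end{remark}

\section{Transmission through a barrier}\label{sec:barrier}

We show that a weak coupling between two spaces can be reproduced exactly by a barrier of length one.

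Fix $R>0$ and put $F=R+3$. Let $L$ and $\RR$ be Hilbert spaces with $\dim L<\infty$. Let $B$ and $D'$ be bounded self-adjoint operators in $L$ and $\RR$, let $Z\colon L\to\RR$ be linear, and let $\zeta>0$. The operator $Q$ in $L\oplus L^2(\R_+;L)\oplus\RR$ is defined by the form
\begin{multline}\label{eq:Q}
\ip{Bu}u+\int_0^\infty\bigl(|w'|^2+F|w|^2\bigr)dt+|w(0)|^2+\ip{D'r}r\\
-2\zeta\ip u{w(0)}-2\zeta\ip{Zw(1)}r .
\end{multline}
Let $J$ be the inclusion of $L\oplus\RR$, and put $P_Q=\one_{(-\infty,F)}(Q)$.

\begin{proposition}[exact transmission]\label{prp:barrier}
There are $\zeta_0,C>0$, depending only on $R$, with the following property. Let $\zeta\le\zeta_0$ and
\[
D=\begin{pmatrix}D_L&-\zeta^2Y^*\\-\zeta^2Y&D_\RR\end{pmatrix}=D^*,\qquad\|D_L\|,\|D_\RR\|\le R,\quad\|Y\|\le2 .
\]
Then one can choose $(B,D',Z)$ so that the following hold.
\begin{enumerate}
\item There is a unitary $U\colon L\oplus\RR\to\ran P_Q$ with $U^*QU=D$ and $\|U-J\|\le C\zeta$. The operator $\Gamma=U^*J$ satisfies $\Gamma L=L$ and $\|\Gamma-1\|\le C\zeta^2$.
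\item On $[F,\infty)$, the compression to $L$ of the spectral measure of $Q$ has a density of norm at most $C\zeta^2\lambda^{-2}$.
\item We have $\|Z\|\le C\|Y\|$ and
\[
\|B-D_L\|+\|D'-D_\RR\|+\|Z-G(D_\RR)^{-1}Y\|\le C\zeta^2,
\]
where $G(z)=e^{-\varkappa}/(1+\varkappa)$ and $\varkappa=\sqrt{F-z}$. The map $(D_L,D_\RR,Y)\mapsto(B,D',Z)$ respects orthogonal direct sums.
\item For a second set of data, marked by the superscript $0$,
\begin{multline*}
\|(B-B^0)-(D_L-D_L^0)\|_1+\|D'-D'^0\|_1+\|Z-Z^0\|_1\\
\le C\bigl(\zeta^2\|D_L-D_L^0\|_1+\|D_\RR-D^0_\RR\|_1+\|Y-Y^0\|_1\bigr).
\end{multline*}
\end{enumerate}
\end{proposition}

\begin{proof}
First let $(B,D',Z)$ be any triple with $\|B\|,\|D'\|\le R+1$ and $\|Z\|\le C_0$. Here $C_0$ is three times the maximum of $1/G$ on $[-R-1,R+1]$.

The scalar half-line form in \eqref{eq:Q} has spectrum $[F,\infty)$. At the points $0$ and $1$ its Green function takes the values
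\[
G_{00}=\frac1{1+\varkappa},\qquad G_{01}=G,\qquad G_{11}=G\cdot\Bigl(\cosh\varkappa+\frac{\sinh\varkappa}\varkappa\Bigr).
\]
These are bounded on $\mathbb C\setminus[F,\infty)$ and continuous up to either side of the cut. Eliminating $w$ gives
\[
\Phi(z):=J^*(Q-z)^{-1}J=\bigl(B\oplus D'-z-\zeta^2\Xi(z)\bigr)^{-1},\qquad
\Xi=\begin{pmatrix}G_{00}&GZ^*\\GZ&G_{11}ZZ^*\end{pmatrix}.
\]
For small $\zeta$ and $|z|\ge R+2$ the inverse exists and has norm $O(1/|z|)$. Hence the spectrum of $Q$ lies in $(-R-2,R+2)\cup[F,\infty)$. Also $\|\operatorname{Im}\Phi(\lambda+i0)\|\le C\zeta^2\lambda^{-2}$ for $\lambda\ge F$, which proves (2). Since the coupling terms have relative form bound $O(\zeta)$, we have $\|P_Q-JJ^*\|=O(\zeta)$.

For a function $\varphi$, write $[\varphi]=-\frac1{2\pi i}\oint_{|z|=R+2}\varphi(z)\,dz$. Then
\[
J^*P_QJ=[\Phi]=1+O(\zeta^2),\qquad J^*QP_QJ=[z\Phi]=(B\oplus D')[\Phi]-\zeta^2[\Xi\Phi].
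\]
Let $[\Phi]=\Gamma^*\Gamma$ be the block Cholesky factorisation with $\Gamma L=L$ and positive diagonal blocks. Then $U=P_QJ\Gamma^{-1}$ is unitary onto $\ran P_Q$, we have $U^*J=\Gamma$, and
\[
U^*QU=(\Gamma^*)^{-1}(B\oplus D')\Gamma^*-\zeta^2(\Gamma^*)^{-1}[\Xi\Phi]\Gamma^{-1}.
\]
The first term leaves $\RR$ invariant. The block of $[\Xi\Phi]$ from $\RR$ to $L$ is $Z^*G(D')+O(\zeta^2\|Z\|)$. So the equation $U^*QU=D$ takes the form
\begin{equation}\label{eq:fixed}
B=D_L-\zeta^2\Psi_1,\qquad D'=D_\RR-\zeta^2\Psi_2,\qquad Z=G(D_\RR-\zeta^2\Psi_2)^{-1}(Y-\zeta^2\Psi_3),
\end{equation}
with $\Psi_k=\Psi_k(\zeta;B,D',Z)$ and $\|\Psi_3\|\le C\|Z\|$.

The $\Psi_k$ are norm convergent power series in $\zeta^2$. They arise from the Neumann series for $\Phi$ and from the binomial series for the square roots and inverses in $\Gamma^{\pm1}$. Their terms are built, by products and contour integrals, from $Z$, $Z^*$ and resolvents of $B$ and $D'$ of norm at most one. Changing one factor at a time shows that the $\Psi_k$ are bounded and Lipschitz, with Lipschitz constants that depend only on $R$, both in operator norm and in trace norm. The same holds for $T\mapsto G(T)^{-1}$, because $1/G$ is analytic for $|z|<F$.

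For small $\zeta$ the right-hand side of \eqref{eq:fixed} therefore maps our set of triples into itself, with Lipschitz constant $O(\zeta^2)$ in both norms. Its fixed point satisfies (1) and (3). Comparing the iterations for two sets of data gives (4).
\end{proof}

\section{From networks to manifolds}\label{sec:geometry}

We treat the two parts of Theorem~\ref{thm:main} side by side.

In \emph{case} (a), the boundary of a core is the union of its ports, which are spheres.

In \emph{case} (b), we exhaust $X$ by compact connected smooth domains $X_n\subset\operatorname{int}X_{n+1}$, such that no component of $X\setminus X_n$ is relatively compact. Put $X_0=\emptyset$. Choose components $S_n$ of $\partial X_n$ so that $S_n$ and $S_{n+1}$ lie in the same component of $X_{n+1}\setminus\operatorname{int}X_n$. A core is then some $X_n$ with a metric, its ports are cubes in $S_n$, and the next core will be $X_{n+1}$.

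A \emph{network} attached to a core $K$ consists of the following data:
\begin{itemize}
\item a finite vertex set $V\supset I$, with masses $\omega_v\ge0$ and conductances $a_{vv'}\ge0$;
\item finitely many \emph{pendant edges} $e\cong[0,1]$, whose points $0$ are distinct vertices outside $I$;
\item positive functions $h_e$ on these edges with $h_e''=Fh_e$, and constants $c_e\ge0$, not all zero.
\end{itemize}
Only ports and initial points of pendant edges may have mass zero. We assume that $K$ and the network together are connected. The form is
\begin{equation}\label{eq:network}
\int_K|du|^2+\sum_{\{v,v'\}}a_{vv'}(f_v-f_{v'})^2+\sum_e\Bigl(\int_0^1h_e^2|f_e'|^2+c_ef_e(1)^2\Bigr),
\end{equation}
where $\gamma_iu=f_i$ and $f_e(0)$ is the value at the initial vertex. The squared norm is $\int_Ku^2+\sum\omega_vf_v^2+\sum\int h_e^2f_e^2$.

\begin{proposition}[thickening a network]\label{prp:thick}
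Attach a load to \eqref{eq:network} through the functionals $f_e(1)$. Let $A$ be the resulting operator, let $E<F$ with $E\notin\sigma(A)$, and fix a pendant edge $e_*$. Then there are cores $K_j$, with ports indexed by the pendant edges and with constants $c_e$, such that:
\begin{enumerate}
\item $K$ is a Riemannian subdomain of $K_j$, and $\dist(K,\partial K_j)\ge1/2$;
\item with the same load, $A_j\to A$ below $E$, the spaces being identified so that $L^2(K)$ and $\KK$ stay fixed;
\item no eigenfunction of the form of $K_j$ vanishes on the port $e_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We make five successive approximations. Each satisfies conditions (M1) and (M2) of Lemma~\ref{lem:criterion}, so a diagonal argument gives (2). Parts of the approximating spaces that have no counterpart in the limit are placed in mutually orthogonal subspaces. Bounded sequences in them then tend weakly to zero.

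\step{Step 1: a metric graph.}
Replace each conductance $a>0$ by an edge of length $\ell$ and constant weight $a\ell$, and each zero mass by $\ell$. Conditions (M1) and (M2) are immediate as $\ell\to0$. Fix a small $\ell$ with $\pi^2/\ell^2\ge F$. Every edge now has a weight $\rho_e$, equal to $h_e^2$ on pendant edges, and its Dirichlet spectrum lies in $[F,\infty)$.

\step{Step 2: a model with rigid vertices.}
Replace each vertex by a piece $\Omega_v$ of volume $\omega_v$. Replace each edge by a tube with metric $dt^2+\rho_e(t)^{2/(m-1)}g_0$, where the cross-section has $g_0$-volume one. The free ends of the pendant tubes are the new ports. Metrics need not match across the seams. For now, we admit only functions that are constant on each $\Omega_v$. Their components with transversal mean zero vanish at both ends of each tube. So the form is that of the metric graph plus a decoupled form that is at least $F$.

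In case (a), the $\Omega_v$ are spheres with holes and the cross-sections are spheres. This completes the step.

In case (b), the $\Omega_v$ and the cross-sections are cubes. Let $\mathcal C=\partial X_{n+1}\times[0,1]$ be a collar disjoint from $X_n$, with $t=1$ on the boundary. Let the pendant tubes run vertically through $\mathcal C$ over $S_{n+1}$. Since $m\ge3$, the other pieces can be embedded between $X_n$ and $\mathcal C$, the cube of an old port having that port as a face. The rest of $X_{n+1}$ consists of $W_1=N\times[0,1]\subset\mathcal C$ and a set $W_0$ outside $\mathcal C$, both of which we may take Lipschitz. Each component of $W_0$ borders on $K$ or on a cube.

Choose a metric $g_j$ on $N$ in which each hole is surrounded by a cylinder of length $j$ and fixed cross-section. There are then functions $\varphi_e$ of energy $O(1/j)$, equal to $1$ at the hole of the tube $e$ and to $0$ at the others. With a fixed metric $g$, use
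\[
\eps^2g\ \text{ on }W_0,\qquad dt^2+\eps^2e^{-4\sqrt Ft/(m-1)}g_j\ \text{ on }W_1,
\]
where $\eps=\eps_j\to0$ sufficiently fast.

For (M1), extend a function on the graph by $\sum_ef_e(t)\varphi_e$ to $W_1$, and by any $H^1$-extension to $W_0$. The additional energy is $O(\eps^{m-3}/j)+O_j(\eps^{m-2})$, and the additional norm tends to zero.

For (M2), bounded energy and norm imply that $\eps^{m-2}\|u\|^2_{H^1(W_0,g)}$ is bounded. Hence the mass of $u$ on $W_0$ tends to zero, and so does $\eps^{m-1}\int_Nu(\cdot,0)^2\,d\mathrm{vol}_{g_j}$. On each vertical line in $W_1$, substituting $w=e^{-\sqrt Ft}u$ gives
\[
\int_0^1e^{-2\sqrt Ft}\bigl(|u'|^2-Fu^2\bigr)dt\ge-\sqrt F\,u(0)^2 .
\]
So $W_0\cup W_1$ contributes at least $-o(1)$ in (M2).

\step{Step 3: removing the constraint.}
We modify $\Omega=\Omega_v$, depending on $n\to\infty$, so that sequences of bounded energy become constant on it. Condition (M1) is clear, since constants cost no energy.

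In case (a) we use adhering wormholes. Attach $n$ cylinders of radius and length $r$, where $n|\mathbb S^{m-1}|r^{m-1}=1$. The centres $(p_k,p_k')$ of their ends are chosen to equidistribute in $\Omega\times\Omega$. We also require the balls of radius $\eta=cn^{-1/m}$ around them to be disjoint and inside $\Omega$, for a small fixed $c$. Such points are found by dividing $\Omega$ into slowly shrinking cells and treating each pair of cells separately. Note that $r/\eta\to0$.

Let $u_n$ have bounded energy and norm. Extend $u_n$ into the removed balls with uniformly bounded $H^1$-norm (see~\cite{RT} and~\cite[Prop.~4.6]{AP21}). A subsequence converges to some $u$, weakly in $H^1(\Omega)$ and strongly in $L^2(\Omega)$. Radial integration gives
\[
\frac1{|\partial B_r|}\int_{\partial B_r}f^2\le C\eta^{-m}\int_{B_\eta}f^2+Cr^{2-m}|\log r|\int_{B_\eta}|df|^2 .
\]
Now $n\eta^m$ is constant and $r^{2-m}|\log r|/n\to0$. So for smooth $\varphi$, the mean of $(u_n-\varphi)^2$ over all ends of the handles is at most $C\|u-\varphi\|_{L^2}^2+o(1)$. By the energy bound, the mean square difference of $u_n$ between the two ends of the handles is $O(r)$. Equidistribution now yields
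\[
\iint_{\Omega\times\Omega}(\varphi(x)-\varphi(y))^2\,dx\,dy\le C\|u-\varphi\|^2_{L^2}.
\]
Letting $\varphi\to u$ shows that $u$ is constant. The mass of $u_n$ on the handles is $O(r)$, and (M2) follows.

In case (b), write $\Omega=[1,2]\times[0,1]^{m-1}$. Put $T_2=\partial_2+x_1\partial_3$ and $T_k=\partial_k$ for $k\ne2,3$. Declare the fields $nT_k$ $(k\ne3)$ and $\omega_v^{-1}n^{1-m}\partial_3$ to be orthonormal. The volume form is $\omega_v\,dx$, and bounded energy forces $T_ku_n\to0$ in $L^2$.

Let $\bar u_n$ be the mean of $u_n$ over $x_1$. Then $u_n-\bar u_n\to0$ in $L^2$, so $\partial_2\bar u_n+x_1\partial_3\bar u_n\to0$ in $L^2([1,2];H^{-1})$. It follows that $\nabla\bar u_n\to0$ in $H^{-1}$. Ne\v cas' inequality~\cite{Ne} states that $\|f\|_{L^2}\le C\|\nabla f\|_{H^{-1}}$ for $f$ of mean zero on a cube. Hence a subsequence of $u_n$ converges in $L^2(\Omega)$ to a constant. Every face is transversal to some $T_k$, so the traces converge to the same constant on compact subsets of the open faces. Together with Rellich's theorem outside the cubes, this proves (M2).

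\step{Step 4: smoothing.}
The metric is now piecewise smooth. Approximate it almost everywhere, with uniform bi-Lipschitz bounds, by smooth metrics that agree with it on $K$. Conditions (M1) and (M2) follow from dominated convergence and Rellich's theorem. For $1/4\le t\le3/4$ we keep the form $dt^2+g_t$ on the pendant tubes in case (a), and on $\mathcal C$ in case (b). This gives (1).

\step{Step 5: a generic perturbation.}
We vary the metric in a small ball outside $K$, the pendant tubes and $\mathcal C$. All eigenvalues $\lambda$ of the new core form $\nn$ are positive. Let $u,v\ne0$ solve $\Delta f=\lambda f$ in the interior. The first variation of $\int(\ip{du}{dv}-\lambda uv)$ with respect to the metric is given by the tensor
\[
-du\odot dv+\tfrac12\bigl(\ip{du}{dv}-\lambda uv\bigr)g .
\]
Since $m\ge2$, the tensor $du\odot dv$ is a multiple of $g$ only where it vanishes. If the variation vanished on the ball, we would thus have $uv=0$ there, contrary to unique continuation. So it is non-zero for some variation of the metric.

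Applied to two orthogonal eigenfunctions, this shows that multiple eigenvalues can be split. Now let $\lambda$ be simple with $\gamma_{e_*}u=0$. Solve $\nn(v,\cdot)-\lambda\ip v\cdot=\gamma_{e_*}$ with $v\perp u$. Testing the differentiated eigenvalue equation with $v$ shows that the derivative of $\gamma_{e_*}u$ is minus the variation above. Hence, for each $k$, the metrics whose first $k$ eigenvalues are simple with $\gamma_{e_*}u\ne0$ form an open dense set. Baire's theorem gives (3).
\end{proof}

\section{Proof of the main theorem}\label{sec:proofs}

\subsection{Enlarging the core}

\begin{proposition}[adding a shell]\label{prp:shell}
Consider an admissible system with cut $E$, pivot value $\alpha$ and gap $\vartheta$. Let $\mu,\vartheta'>0$ satisfy
\[
\mu\notin\sigma(A),\qquad\mu+2\vartheta'<\min\{E,\inf\sigma_\ess(A)\}.
\]
Let $r\ge1$ be an integer, and assume $\mu>\alpha+\vartheta$ if $r\ge2$. Let $\psi'$ be the first basis vector of $\R^r$. Finally, let $\FF\subset\ran P$ be finite and let $\eps>0$.

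Then there is an admissible system, with operator $A'$, cut $E$, gap $\vartheta'$ and pivot value $\alpha'<\mu+\vartheta'$, that has the following properties.
\begin{enumerate}
\item Its core $K'$ contains $K$, and $\dist(K,\partial K')\ge1/2$. No eigenfunction of the form of $K'$ vanishes on all loaded ports.
\item There is a unitary $U\colon\ran P\oplus\R^r\to\ran P(A')$ with $U^*A'U=A_<\oplus\mu$ and
\begin{gather*}
\|(U\xi)|_K-\xi|_K\|\le\eps\|\xi\|\quad(\xi\in\ran P),\\
\|(U\xi)|_{K'}\|\ge\|\xi\|-\eps\quad(\xi\in\FF),\qquad\|(U\psi')|_{K'}\|\le\eps .
\end{gather*}
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $R$ so that $R-1$ exceeds $E$, $\|D\|$ and $\|\lambda\|_\infty$, and put $F=R+3$. We modify the system in several steps and keep the letters $A$, $D$, $b_i$ for the current objects. To \emph{correct} means to apply Corollary~\ref{cor:correct}. This restores the low part up to a unitary close to the identity. Each parameter is chosen after all earlier ones have been fixed.

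\step{Step 1: a reserve at high energy.}
Let $\Theta=|I|\,\mathrm{Id}+\one\one^T$. Attach to the ports, in addition to the load, multiplication by $\lambda$ in $L^2([F,\infty);\R^I)$. As coupling vectors take the columns of $\eta\lambda^{-1}\Theta^{1/2}$. We call this operator the \emph{reserve}. The matrix spectral measure of its coupling vectors is $\eta^2\Theta\lambda^{-2}d\lambda$.

By Lemma~\ref{lem:criterion}, the new operator converges to $A$ below $E$ as $\eta\to0$. Fix a small $\eta>0$ and correct in $\KK$. Conditions (A2)--(A4) persist.

\step{Step 2: the new pivot.}
Add the summand $\mu$ on $\R^r$ to the load. The basis vectors other than $\psi'$ become atoms of $\Omega$. Couple $\psi'$ to $\psi$ by adding $-\zeta^2(\psi\otimes\psi'+\psi'\otimes\psi)$ to $D$, where $(x\otimes y)v=\ip vyx$.

Put $x=(A-\mu)^{-1}\psi$ and $T=x\otimes\psi'-\psi'\otimes x$. Then
\[
[T,A\oplus\mu]=-(\psi\otimes\psi'+\psi'\otimes\psi).
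\]
So the coupled operator differs from $e^{\zeta^2T}(A\oplus\mu)e^{-\zeta^2T}$ by $O(\zeta^4)$ in trace norm. A correction in $\KK\oplus\R^r$ of trace norm $O(\zeta^4)$ therefore makes its low part equivalent to $A_<\oplus\mu$. Write the resulting load operator as
\[
D=D^0+D^1,\qquad D^0=\begin{pmatrix}\alpha&-\zeta^2\\-\zeta^2&\mu\end{pmatrix}\oplus\lambda\quad\text{on }(\R\psi\oplus\R\psi')\oplus L^2(\Omega).
\]
Up to $O(\zeta^4)$ in trace norm, $D^1$ consists of the terms $q$ and $k$ of the cooperative load of Step~1.

\step{Step 3: a cell space.}
Since $\sigma_\ess(D)$ is the essential spectrum of multiplication by $\lambda$, the set $\{\lambda<\mu+2\vartheta'\}$ consists of finitely many atoms. Choose a cell space $L=\operatorname{span}\{\psi,f_1,\dots,f_N\}$ that has these atoms among its cells. Take it so large that Lemma~\ref{lem:stable}\,(2) applies, that
\begin{equation}\label{eq:tail}
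\|D^1-P_LD^1P_L\|_1=O(\zeta^4),
\end{equation}
and that the $b_i$ and the original load components of the vectors in $\FF$ lie within $\zeta^4$ of $L$. Subdivide the cells according to the values of $\lambda$, so that $\lambda$ oscillates by at most $\tau$ on each. Then $N=O(1/\tau)$ as $\tau\to0$, and we may assume
\begin{equation}\label{eq:fine}
(N+1)\tau^2\le\zeta^6 .
\end{equation}
There is a unitary $W$, with $W-1$ of rank at most $2|I|$ and norm $O(\zeta^4)$, that maps all $b_i$ into $L$. Conjugate the load by $W$ and put the change of $D$ into $D^1$. Now $b_i\in L$, and \eqref{eq:tail} still holds.

\step{Step 4: the barrier and its signs.}
Let $\RR$ be the orthogonal complement of $L$ in the load space. It contains $\psi'$. Apply Proposition~\ref{prp:barrier} to $D$ and to $D^0$.

The data of $D^0$ form a direct sum. It has one summand for $(\psi,\psi')$, one for each cell, and one for the rest of $\Omega$. Hence $B^0$ is diagonal in the basis $\psi,f_1,\dots,f_N$, and
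\[
Z^0\psi=z_0\psi',\qquad z_0=G(\mu)^{-1}+O(\zeta^2),\qquad\|Z^0f_j\|\le C\tau/\zeta^2 .
\]
The vectors $Z^0f_j$ lie in mutually orthogonal reducing subspaces of $D'^0$. We can therefore write $\RR=\R\psi'\oplus L^2(\Omega')$ in such a way that
\[
D'^0=(\mu+O(\zeta^2))\oplus\lambda',\qquad\lambda'\ge\mu+2\vartheta'-O(\zeta^2),\qquad Z^0f_j\ge0 .
\]
By \eqref{eq:tail} and Proposition~\ref{prp:barrier}\,(4),
\begin{equation}\label{eq:errors}
\|B-B^0-P_LD^1P_L\|_1+\|D'-D'^0\|_1+\|Z-Z^0\|_1=O(\zeta^2).
\end{equation}

Put $\tilde b_i=\Gamma^{-1}b_i\in L$. By \eqref{eq:errors} and Lemma~\ref{lem:stable}, the load $(L,B,\tilde b)$ is cooperative, with margins that do not depend on small $\zeta$. Let $t$ and $t'$ be the functions in \eqref{eq:kernel} for $Z-Z^0$. Their norms are $O(\zeta)$. Add $t(f_j)+\tau/\zeta^2$ to the $j$th entry of the majorant. By \eqref{eq:fine} this is a change of norm $O(\zeta)$, so it is permitted. Lemma~\ref{lem:basis} now gives a basis $(e_x)$ of $L$ with
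\begin{equation}\label{eq:innersigns}
\ip{Be_x}{e_y}<0\quad(x\ne y),\qquad\ip{\tilde b_i}{e_x}>0\quad(b_i\ne0).
\end{equation}

We claim that the load $(\RR,D',(\zeta Ze_x)_x)$ is cooperative, with pivot $\psi'$ and gap $\vartheta'$. The first inequality in \eqref{eq:signs} gives $|(Z-Z^0)e_x|\le\psi_xt'$ pointwise. With $f_0=0$, formula \eqref{eq:basis} gives
\[
Z^0e_x=z_0\psi_x\psi'+Z^0f_x-\theta_x\psi_xZ^0v,\qquad0<\theta_x\le2 .
\]
Here $\|Z^0v\|\le C\tau/\zeta^2=O(\zeta)$ and $\|Z^0f_x\|\le C\psi_x$. Writing $Ze_x=\beta_x'\psi'+a_x'$, we obtain
\[
\beta_x'\ge z_0\psi_x/2,\qquad\|a_x'\|\le C\beta_x',\qquad a_x'\ge-\beta_x'p',\quad\text{where }p'=C(t'+|Z^0v|).
\]
We have $\|p'\|=O(\zeta)$. By \eqref{eq:kernel}, a further addition of norm $O(\zeta)$ to $p'$ takes care of $D'-D'^0$. So \eqref{eq:C1} and \eqref{eq:C2} hold for small $\zeta$, which proves the claim.

\step{Step 5: the exchange.}
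We replace the load $(D,b)$ by $(Q,\tilde b)$. By Proposition~\ref{prp:barrier}\,(1), the part of $(Q,\tilde b)$ below $F$ is unitarily equivalent to $(D,b)$. By part (2), the matrix spectral measure of the $\tilde b_i$ on $[F,\infty)$ has density $O(\zeta^2)\lambda^{-2}$. Subtract this density from that of the reserve. For $\zeta\ll\eta$ the difference is diagonally dominant with positive entries. It is thus a sum of terms $\rho_z(\lambda)zz^T$, where $\rho_z\ge0$ is integrable and $z\in\R^I$ is a coordinate vector or a sum of two. Replace the reserve by the direct sum of the multiplication operators in $L^2(\rho_z\,d\lambda)$, with the constant functions $z_i\ge0$ as coupling vectors.

An operator with finitely many distinguished vectors is determined by their matrix spectral measure, up to unitary equivalence and a decoupled summand. So the exchange changes $A$ only by a unitary that fixes $L^2(K)$, and by decoupled summands with spectrum in $[F,\infty)$. The low part and the response matrix are unchanged. We now fix $\zeta$.

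\step{Step 6: the low part is seen from behind the barrier.}
In the basis $(e_x)$ the barrier consists of scalar half-lines $w_x$. Let $y=w_x(1)$, and let $\hat w$ be the sine transform of the \emph{tail} $w_x|_{(1,\infty)}$. It lies in $L^2([F,\infty),\nu)$, where $d\nu=\pi^{-1}\sqrt{\lambda-F}\,d\lambda$. Subtracting $ye^{-\sqrt F(t-1)}$, whose transform is $y/\lambda$, shows that
\begin{equation}\label{eq:tailform}
\int_1^\infty(|w_x'|^2+Fw_x^2)\,dt=\sqrt F\,y^2+\int\lambda\,(\hat w-y/\lambda)^2d\nu .
\end{equation}
Let $\Pi$ be the projection onto the sum of $\RR$ and the subspaces $L^2([F,F+1],\nu)$ of all tails. We claim that $\Pi$ sees $A$.

For $\xi\in\ran P$ we have $\hat w_{A\xi}=\lambda\hat w_\xi-y(\xi)$. Since $\|A_<\|<F$, iteration gives
\begin{equation}\label{eq:series}
\hat w_\xi(\lambda)=\sum_{k\ge0}\lambda^{-k-1}y(A^k\xi).
\end{equation}
A similar series gives the reserve component of $\xi$. Both are norm convergent series of finite rank operators. With Rellich's theorem for the other components, it follows that $(1-\Pi)P$ is compact. So $\mathcal N=\ran P\cap\ker\Pi$ has finite dimension, and it suffices to show $\mathcal N=0$.

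If $\xi\in\mathcal N$, then \eqref{eq:series} forces $y(A^k\xi)=0$ for all $k$ and all tails. Hence $A\xi\in\mathcal N$, and $\mathcal N$ is spanned by eigenvectors. Such an eigenvector vanishes in $\RR$ and on the tails. The differential equation then gives $w=0$, and the boundary condition $w'(0)=w(0)-\zeta u$ gives $u=0$. So it has no component in the space of $Q$. Before the exchange it therefore had no load component, and it is zero by (A2).

\step{Step 7: cutting at $t=1$.}
Let $\lambda_j\ge F$ be a step function on $[F,j]$ with $|\lambda_j-\lambda|\le1/j$. We make three changes.
\begin{itemize}
\item In \eqref{eq:tailform}, restrict to $[F,j]$ and replace $\lambda$ by $\lambda_j$.
\item Do the same in the reserve and discard its decoupled part. What remains is a finite set of vertices coupled to the old ports.
\item To each old port $i$ attach a \emph{private edge} with form $\int_0^1(|w'|^2+Fw^2)-\frac2j\,\gamma_iu\,w(0)$.
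\end{itemize}
Lemma~\ref{lem:criterion} applies as $j\to\infty$, with load space $\RR$. On the tails, use $\hat w-y/\lambda+y/\lambda_j$ for (M1), and the weak lower semicontinuity of $\int(\lambda_j-F)(\hat w-y/\lambda_j)^2d\nu$ for (M2). Fix a large $j$ and correct in $\ran\Pi$.

The \emph{new load} consists of $\RR$ and the truncated tails. The new ports are the far ends $t=1$ of all edges. The port $x$ is coupled to $\zeta Ze_x\in\RR$ and to the function $1$ on its own tail. The ends of the private edges are unloaded. The new load is cooperative: by Lemma~\ref{lem:stable}\,(3) and (1) its part in $\ran\Pi$ is cooperative for large $j$, and (3) adds the rest. Its essential spectrum above $E$ is finite, because $\sigma_\ess(D')=\sigma_\ess(D)$. The response matrix at the old ports is still close to the original one, so its row sums are positive.

\step{Step 8: a ground state transform.}
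From now on $(D,b)$ denotes the new load. Let $\mathfrak m$ be the part of the form that lies between $\int_K|du|^2$ and this load. It is the sum of $\int_0^1(|w_e'|^2+Fw_e^2)$ over the edges $e$ and of a quadratic form in the vertex and endpoint values. By \eqref{eq:innersigns} and Step~5, the latter has non-positive off-diagonal entries. Eliminating the load gives
\[
\mathfrak q=\mathfrak m-\sum_{e,e'}\ip{D^{-1}b_e}{b_{e'}}\,w_e(1)w_{e'}(1).
\]
By Corollary~\ref{cor:green}, $\mathfrak q$ has the same sign property. It is positive definite on functions that vanish at the old ports, since $\inf\sigma(A)>0$.

Given numbers $s_e>0$, let $h$ equal $1$ at the old ports and satisfy
\begin{equation}\label{eq:h}
\mathfrak q(h,\varphi)=\sum_es_e\varphi_e(1)
\end{equation}
for all $\varphi$ that vanish there. The maximum principle gives $h>0$. For $s=0$, the defect of \eqref{eq:h} at the old port $i$ is the $i$th row sum of the response matrix, which is positive. It stays positive if the $s_x$ on the barrier edges are small. The source on the $i$th private edge affects only the $i$th defect, and lowers it linearly. Choose it so that this defect vanishes. Then \eqref{eq:h} holds for all $\varphi$.

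Substitute $hf$ for the unknown function. The difference $\mathfrak m(hf)-\mathfrak m(h,hf^2)$ consists of the terms $\int h_e^2|f_e'|^2$ and of terms $a_{vv'}(f_v-f_{v'})^2$ with $a_{vv'}\ge0$. So we obtain a network \eqref{eq:network}, with load vectors $h_e(1)b_e$ and constants
\[
c_e=h_e(1)\Bigl(s_e+\sum_{e'}\ip{D^{-1}b_e}{b_{e'}}h_{e'}(1)\Bigr).
\]
It is connected by \eqref{eq:innersigns}. The substitution is unitary, and it does not affect $K$ because $h=1$ at the old ports. The load remains cooperative. The response matrix at the new ports has row sums $h_e(1)s_e>0$.

\step{Step 9: conclusion.}
Apply Proposition~\ref{prp:thick} with a barrier edge as $e_*$, and correct in the load. For a good enough approximation the resulting system is admissible and satisfies (1). Let $U$ be the product of the unitaries of all steps. Those of Steps~5 and~8 fix $L^2(K)$, and the one of Step~5 moves the unit vectors of $L\oplus\RR$ by $O(\zeta)$. All the others are as close to the identity as we wish. Since $L$ has become part of the core and $\psi'$ has stayed in the load, (2) follows.
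\end{proof}

\subsection{Raising the cut}

\begin{lemma}[absorption]\label{lem:absorb}
Let $T$ and $G$ be bounded and self-adjoint. Suppose that $T$ has an orthonormal basis of eigenvectors and $\sigma(T)\subset\sigma_\ess(G)$. Then $T\oplus G$ becomes unitarily equivalent to $G$ after a self-adjoint perturbation of arbitrarily small trace norm.
\end{lemma}

\begin{proof}
Let $(\tau_k)$ list each eigenvalue of $T$ infinitely often. Choose orthonormal vectors $x_k$ with $\sum_k\|(G-\tau_k)x_k\|$ small. A perturbation of small trace norm turns $G$ into an operator $\tilde G$ with $\tilde Gx_k=\tau_kx_k$. Then $T\oplus\tilde G$ is unitarily equivalent to $\tilde G$.
\end{proof}

\begin{proposition}[raising the cut]\label{prp:raise}
Consider an admissible system with cut $E$, pivot value $\alpha$ and gap $\vartheta$. Assume that no eigenfunction of the core form vanishes on all loaded ports. Then there are $E^+>t^+>E+1$ with the following property.

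Let $A_<=T\oplus T_0$, where $T_0$ acts in dimension zero or one. Let $G$ be self-adjoint with
\[
\sigma(T_0)\subset\sigma(G)\subset(\alpha+\vartheta,t^+],\qquad[E,t^+]\subset\sigma(G).
\]
Then for each $\eps>0$ the load can be changed so that the system is admissible with cut $E^+$, and its low part is unitarily equivalent to $T\oplus G$. The gap is unchanged. The pivot value, and the unit vectors in the space of $T$, move by at most $\eps$.
\end{proposition}

\begin{proof}
Above $E$ the spectrum is closed and countable. Choose an interval $[t^+,E^+]$ in its complement, with $t^+>E+1$. For each loaded port add to $\Omega$ a sequence of atoms with $\lambda=E^++1+1/k$, coupled to this port only, with coefficients $\eta2^{-k}$. For small $\eta>0$, correct in the old load space at the cut $E$. The interval $[t^+,E^+]$ stays in the resolvent set.

The projection onto the enlarged load space sees $A$ at the cut $E^+$. Indeed, by Rellich's theorem it suffices to show that the finite-dimensional space $\mathcal N$ of vectors in $\ran\one_{(-\infty,E^+)}(A)$ without load component is zero. The component of such a vector $\xi$ at the $k$th atom of port $i$ is
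\[
\eta2^{-k}\gamma_i\bigl((E^++1+1/k-A)^{-1}\xi\bigr).
\]
By analyticity, $\gamma_i(A^l\xi)=0$ for all $l$ and all loaded ports. So $\mathcal N$ is invariant under $A$. An eigenvector in $\mathcal N$ would be an eigenfunction of the core form that vanishes on all loaded ports. Hence $\mathcal N=0$.

The part of $A$ below $E^+$ is $T\oplus T_0\oplus T_1$, where $T_1$ has countable spectrum in $[E,t^+]$. If $\sigma(T_0)\subset\sigma_\ess(G)$, put $G_1=G$. Otherwise $T_0$ is an eigenvalue of $G$, and we write $G=T_0\oplus G_1$. Add $G_1$ to the load as a decoupled summand, which keeps the load cooperative. By Lemma~\ref{lem:absorb}, a perturbation of arbitrarily small trace norm makes $T_0\oplus T_1\oplus G_1$ equivalent to $G$. Proposition~\ref{prp:correct} realises it by a small change of the load.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (necessity, and the case $\ker H=0$)}

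Conditions (H1) and (H2) hold for every complete connected manifold. We also use the following part of the main theorem of~\cite{Dev}: a semibounded Schr\"odinger operator with locally bounded potential on a complete manifold has a finite-dimensional $L^2$-kernel if its negative spectral subspace is finite-dimensional. Applied to $\Delta-\lambda$, this is (H3).

Conversely, let $H$ act in $\HH$, satisfy (H1)--(H3), and have trivial kernel. Put $\lambda_\ess=\inf\sigma_\ess(H)$.

\step{Exhausting the operator.}
We define spectral parts $H_n$ of $H$, acting in increasing subspaces $\HH_n$ with dense union. They involve numbers $t_n\to\infty$, chosen during the induction. We take $t_0$ large, with $[t_0-1,\infty)\subset\sigma(H)$.

\emph{Case I: the spectral subspace below $\lambda_\ess$ has finite dimension.} By (H3), $\one_{[0,\lambda_\ess]}(H)$ has finite rank. So there are points $\mu_n\in\sigma(H)$ that decrease strictly to $\lambda_\ess$. Choose $s_n$ with $\mu_n<s_n<\mu_{n-1}$, and $\mu_0<s_0<t_0$. Let $H_n$ be the part of $H$ in $[0,\lambda_\ess]\cup[s_n,t_n]$.

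\emph{Case II: that subspace has infinite dimension.} Let $\mu_0<\mu_1<\cdots$ be the eigenvalues below $\lambda_\ess$, with finite multiplicities $r_n$. Let $H_n$ be the part of $H$ in $\{\mu_0,\dots,\mu_n\}\cup[\lambda_\ess,t_n]$.

\step{The induction.}
We construct admissible systems with cores $K_n$, operators $A_n$ and cuts $E_n>t_n$. In Case~I the low part of $A_n$ is equivalent to $H_n\oplus\mu_n$. In Case~II it is equivalent to $H_n$, and $\alpha_n+\vartheta_n<\mu_{n+1}$. Let $U_n$ be the unitary giving the equivalence.

For $n=0$, take $K_0=\emptyset$ and let $D$ be the required low part. Its lowest eigenvalue is isolated, and it is simple by (H2). So the load is cooperative with $p=0$ and a small gap.

Given the $n$th system, apply Proposition~\ref{prp:shell} with $\mu=\mu_{n+1}$. In Case~I take $r=1$ and $\mu+2\vartheta'<s_{n+1}$. In Case~II take $r=r_{n+1}$ and $\mu+2\vartheta'<\mu_{n+2}$. Then apply Proposition~\ref{prp:raise}, with $t_{n+1}=t^+$ and $E_{n+1}=E^+$. In Case~I let $T_0=\mu_n$, and let $G$ be the part of $H$ in $[s_{n+1},s_n)\cup(t_n,t_{n+1}]$. In Case~II there is no $T_0$, and $G$ is the part of $H$ in $(t_n,t_{n+1}]$. This gives the next system.

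Fix a sequence $(x_k)$ in $\bigcup_n\HH_n$ that is dense in $\HH$. At stage $n$, let $\FF$ consist of the vectors $U_nx_k$ with $k\le n$ and $x_k\in\HH_n$, and take $\eps\le2^{-n-1}$ small enough. Define $V_n\colon\HH_n\to L^2(K_n)$ by $V_nx=(U_nx)|_{K_n}$. Then
\begin{align}
\|(V_{n+1}x)|_{K_n}-V_nx\|&\le2^{-n}\|x\|&&(x\in\HH_n),\label{eq:cauchy}\\
\|V_{n+1}x_k\|&\ge\|x_k\|-2^{-n}&&(k\le n,\ x_k\in\HH_n).\label{eq:tight}
\end{align}
In Case~I, the unit eigenvector of the extra summand $\mu_{n+1}$ has norm at most $2^{-n}$ on $K_{n+1}$.

\step{The limit.}
The union $M=\bigcup_nK_n$ is a connected Riemannian manifold without boundary, of the type required in (a) or (b). It is complete, because the $K_n$ are compact and $\dist(K_n,\partial K_{n+1})\ge1/2$.

By \eqref{eq:cauchy}, the limit $Vx=\lim_nV_nx$ exists in $L^2_{\mathrm{loc}}(M)$ for $x\in\bigcup_n\HH_n$. It defines a contraction $V\colon\HH\to L^2(M)$ with
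\[
\|(Vx)|_{K_n}-V_nx\|\le2^{1-n}\|x\|\qquad(x\in\HH_n).
\]
By \eqref{eq:tight}, $V$ is an isometry.

Let $f\in C_c^\infty(M)$. For large $n$ we have $f\in\dom A_n$ and $A_nf=\Delta f$. Hence
\[
\|f-P(A_n)f\|\le\|\Delta f\|/E_n\to0 .
\]
In Case~I, the component of $f$ along the extra eigenvector also tends to zero. Therefore $\|V_n^*f\|\to\|f\|$. Since $\|V^*f\|\ge\|V_n^*f\|-2^{1-n}\|f\|$, the adjoint $V^*$ is an isometry too. So $V$ is unitary.

Finally, $\ip{V_nx}{\Delta f}=\ip{V_nHx}f$ for $x\in\HH_n$, and this identity passes to the limit. As $M$ is complete, $\Delta$ is essentially self-adjoint on $C_c^\infty(M)$. Hence $Vx\in\dom\Delta$ and $\Delta Vx=VHx$ for all $x\in\bigcup_n\HH_n$. This space is an operator core for $H$, so $\Delta=VHV^*$.\qed

\subsection{Proof of Theorem \ref{thm:main} (the case $\ker H\ne0$)}

The kernel is one-dimensional by (H2), and it lies in every $\HH_n$. We change the definition of admissibility. In (A1), we replace $\inf\sigma(A)>0$ by the condition that $A\ge0$ has $0$ as a simple isolated eigenvalue. In place of (A4) we require that a null vector $h$ equals $1$ on $K$. For $K\ne\emptyset$ it follows that $\inf\sigma(D)>0$, and the new (A4) is equivalent to $\Lambda\one=0$. The proof then needs three modifications.

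\step{Row sums.}
Before each correction, we adjust the constants $c_i$ so that the row sums of the response matrix vanish again. The adjustment tends to zero with the perturbation. In Step~2 of Proposition~\ref{prp:shell} it is $O(\zeta^4)$, since eliminating $\psi'$ changes $D$ by $-\zeta^4\mu^{-1}\psi\otimes\psi$. It is a form perturbation of finite rank, so it contributes the same order to $d_E$. In Proposition~\ref{prp:raise}, the hypothesis on the core is used only below $E^+$, where it is stable under small changes of the $c_i$.

\step{Corrections.}
The perturbed operator now has a null vector $h'$, close to $h$ and equal to $1$ on the core. We apply Proposition~\ref{prp:correct} or Corollary~\ref{cor:correct} in the orthogonal complements of the null vectors. In place of $\Pi$ we use the projection $\Pi'$ onto $\ran\Pi\ominus\Pi h'$. It sees the restricted operator, because for $\xi\perp h'$ in the low subspace
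\[
\|\Pi'\xi\|=\min_t\|\Pi(\xi-th')\|\ge\kappa\|\xi\| .
\]
The resulting correction annihilates $h'$, which therefore remains a null vector. As long as the core is empty, ordinary corrections suffice up to Step~8.

\step{The ground state transform.}
In Step~8 take $s=0$, and let $h$ be the null vector. It satisfies \eqref{eq:h} for all $\varphi$. With a suitable sign it is positive, by the Perron--Frobenius argument for the connected form $\mathfrak q\ge0$. Here $\mathfrak q$ is defined because the new load has spectrum above $\mu/2$. The new row sums are zero, as required.

The rest of the proof is unchanged.\qed

\appendix
\section{Exact correction of operators on varying Hilbert spaces}\label{app}

\begin{proposition}[exact correction]\label{prp:correct}
Given $R,\kappa>0$, there are $\tau_0,C>0$ with the following property. Let $A\ge-R$, $|E|\le R$ and $\dist(E,\sigma(A))\ge1/R$, and let $\Pi$ see $A$ with constant $\kappa$. Let $X$ be self-adjoint in $\ran P$ with $\|X\|_1\le\tau_0$. Then there are a self-adjoint $\delta=\Pi\delta\Pi$ and a unitary $U\colon\ran P\to\ran P(A+\delta)$ such that
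\[
U^*(A+\delta)U=A_<+X,\qquad\|\delta\|_1+\|U-1\|\le C\|X\|_1 .
\]
\end{proposition}

\begin{proof}
For small $\delta$, put $P_\delta=P(A+\delta)$ and $U_\delta=P_\delta(PP_\delta P)^{-1/2}$ on $\ran P$. Expand the Riesz integrals for $P_\delta$ and $(A+\delta)P_\delta$ in Neumann series. The linear term of $PP_\delta P$ vanishes, and that of $P(A+\delta)P_\delta P$ is $P\delta P$. Hence
\[
U_\delta^*(A+\delta)U_\delta=A_<+P\delta P+N(\delta),
\]
where every term of $N$ contains $\delta$ at least twice. In particular,
\[
\|N(\delta)-N(\delta')\|_1\le C(\|\delta\|+\|\delta'\|)\,\|\delta-\delta'\|_1 .
\]
On $\ran P$ we have $S=P\Pi P\ge\kappa^2$. So $\delta(Y)=\Pi S^{-1}YS^{-1}P\Pi$ satisfies $P\delta(Y)P=Y$. The equation $Y=X-N(\delta(Y))$ is solved by contraction in the ball $\|Y\|_1\le2\|X\|_1$.
\end{proof}

\begin{corollary}[restoring the low part]\label{cor:correct}
Let $A$ and $A'$ satisfy the spectral bounds of Proposition~\ref{prp:correct}. Let $\Pi$ be a projection in the space of $A'$ that sees $A$ or $A'$ with constant $\kappa$. If $d_E(A,A')$ is small enough, there are a self-adjoint $\delta=\Pi\delta\Pi$ and a unitary $U\colon\ran P(A)\to\ran P(A'+\delta)$ with
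\[
U^*(A'+\delta)U=A_<,\qquad\|\delta\|_1+\|U-1\|\le C\,d_E(A,A').
\]
The threshold and $C$ depend only on $R$ and $\kappa$.
\end{corollary}

\begin{proof}
The projections $P$ and $P'=P(A')$ are close in norm, so $\Pi$ sees $A'$ with constant $\kappa/2$. Let $W=P'(PP'P)^{-1/2}$ on $\ran P$. Apply the proposition to $A'$ with $X=WA_<W^*-A'_<$.
\end{proof}

The last lemma strengthens Mosco convergence~\cite{Mo} so as to exclude spurious spectrum below $F$.

\begin{lemma}[a convergence criterion]\label{lem:criterion}
Let $\nn_j$ and $\nn$ be uniformly semibounded closed forms in closed subspaces of one Hilbert space. Let $\gamma_j$ and $\gamma$ be form-bounded maps to $\R^I$. Suppose that $\nn$ has no essential spectrum below $F>0$, and that:
\begin{itemize}
\item[(M1)] every $u\in\dom\nn$ is a norm limit of vectors $u_j$ with $\nn_j(u_j)\to\nn(u)$;
\item[(M2)] if $u_j\rightharpoonup u$ and $\nn_j(u_j)$ is bounded along a subsequence, then $u\in\dom\nn$, and along this subsequence $\gamma_ju_j\to\gamma u$ and
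\[
\liminf\bigl(\nn_j(u_j)-F\|u_j\|^2\bigr)\ge\nn(u)-F\|u\|^2 .
\]
\end{itemize}
Attach the same load to all forms, and call the operators $A_j$ and $A$. Then $A_j\to A$ below every $E<F$ with $E\notin\sigma(A)$.
\end{lemma}

\begin{proof}
Let $N_j$ and $N$ be the operators of the forms, with resolvents $R_j(z)$ and $R(z)$. For very negative $z$, (M1) and (M2) imply that the minimisers of
\[
\nn_j(u)-z\|u\|^2-2\ip fu-2\ip y{\gamma_ju}
\]
converge in norm to the minimiser of the limit functional. Hence $R_j(z)\to R(z)$ strongly, while $R_j(z)\gamma_j^*$ and $\gamma_jR_j(z)\gamma_j^*$ converge in norm.

Let $E_1<F$ lie outside $\sigma(N)$. The spectral projections of $N_j$ below $E_1$ converge strongly to that of $N$, which has finite rank. By (M2), no sequence of unit vectors in their ranges tends weakly to zero. So the ranks eventually agree, and the projections converge in norm. Thus $N_j\to N$ below every such $E_1$. By the resolvent identity, the norm convergences above extend, uniformly, to any contour in $\{\operatorname{Re}z<F\}$ that avoids $\sigma(N)$.

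Since $E\notin\sigma(A)$, both $N$ and $D$ have discrete spectrum near $E$. Take a contour around the spectrum of $A_<$ that crosses the real axis near $E$, outside $\sigma(N)\cup\sigma(D)$. Put
\[
R_j^0=R_j(z)\oplus(D-z)^{-1},\qquad T_j(u,v)=\bigl(\gamma_ju,(\ip{b_i}v)_i\bigr),\qquad\varsigma=-\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
Krein's formula reads
\[
(A_j-z)^{-1}=R_j^0-R_j^0T_j^*\bigl(\varsigma+T_jR_j^0T_j^*\bigr)^{-1}T_jR_j^0 .
\]
The limit of the finite matrix in the middle is invertible on the contour. So the second term, which has rank at most $2|I|$, converges uniformly in trace norm. Integrating against $1$ and $z$ gives trace norm convergence of the spectral projections and of the low parts. Doing this with a crossing point on each side of $E$ also shows that $\sigma(A_j)$ eventually avoids a neighbourhood of $E$.
\end{proof}

\end{document}
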